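\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
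\DeclareMathOperator{\dv}{div}

\title[An explicit exponent for Chow stability of K3 surfaces]
{Chow Stability of Polarized K3 Surfaces: an Explicit Exponent
for All Degrees and Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J28, 14L24; Secondary 14J10, 14G17}
\keywords{K3 surfaces, Chow stability, ADE singularities,
log canonical thresholds, Koszul complex}

\begin{document}
\begin{abstract}
Let $(X,L)$ be a polarized K3 surface with at worst ADE singularities
over an algebraically closed field of any characteristic. We show that
$|L^{\otimes r}|$ defines a Chow stable embedding for every $r\ge60$,
and for every $r\ge30$ if $X$ is smooth. Z.~Li proved stability over
$\mathbb C$ for $r\ge2^{31}(L^2+1)^3$. We also show that stability can
fail for $r=4$. The main tool is an inequality bounding the Chow weight
in terms of the weight on quadrics and a log canonical threshold.
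\end{abstract}
\maketitle

\section{Introduction}

The GIT construction of the moduli space of stable curves uses an
exponent that is small and does not depend on the genus or on the
characteristic: the $r$-canonical model is Chow stable for $r\ge5$
\cite{Mumford}. For surfaces, most stability theorems are asymptotic,
beginning with Gieseker's theorem on surfaces of general type
\cite{Gieseker}. For complex K3 surfaces, the main earlier results are
the following.
\begin{itemize}
\item Viehweg \cite{Viehweg} obtained quasi-projective moduli spaces
from linearizations other than the Chow linearization.
\item Explicit GIT models were studied by Shah in degrees $2$ and $4$
\cite{Shah2,Shah4}, and by Li and Tian in degrees $6$ and $8$
\cite{LiTian}.
\item For primitive polarizations and Picard number one, Morrison
\cite{Morrison} proved Hilbert stability in degree at least $12$.
Farkas and Rim\'anyi \cite{FR} proved that the second Hilbert point
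is semistable.
\item Donaldson's theorem \cite{Donaldson} gives asymptotic Chow
stability of all smooth polarized K3 surfaces.
\item Answering a question of Pandharipande, Li \cite{Li} proved that
a polarized K3 surface $(X,L)$ of degree $2d$ with ADE singularities
is Chow stable under $|L^{\otimes r}|$ for $r\ge2^{31}(2d+1)^3$.
His bound for smooth surfaces is $2^{24}(2d+1)^3$.
\end{itemize}

We replace Li's bounds by small absolute constants and remove the
restriction on the ground field. A \emph{K3 surface with at worst ADE
singularities} is a projective surface with at worst rational double
points whose minimal resolution $\tX$ is a K3 surface.

\begin{theorem}\label{thm:main}
Let $X$ be a K3 surface with at worst ADE singularities over an
algebraically closed field of any characteristic, and let $L$ be an
ample line bundle on $X$. The embedding defined by $|L^{\otimes r}|$
is Chow stable for all $r\ge60$. If $X$ is smooth, it is Chow stable
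for all $r\ge30$.
\end{theorem}

The first assertion is a special case of a statement that also
applies to primitive polarizations.

\begin{theorem}\label{thm:general}
Let $X\subset\PP^g$ be a K3 surface with at worst ADE singularities
over an algebraically closed field, embedded by a complete linear
system. Suppose that $g>3600$ and that $\tX$ contains no integral
curve of arithmetic genus one and degree less than $60$. Then $X$ is
Chow stable.
\end{theorem}

Very ampleness alone does not imply stability.

\begin{proposition}\label{prop:unstable}
For $(d,r)=(1,3)$, $(1,4)$ and $(2,3)$, there is a complex polarized
K3 surface $(X,L)$ of degree $2d$ whose embedding by $|L^{\otimes r}|$
is not Chow semistable. The surface has one node if $d=1$ and is
smooth if $d=2$.
\end{proposition}

\begin{remark}
The best constant in Theorem~\ref{thm:main} therefore lies between $5$
and $60$, and between $4$ and $30$ for smooth surfaces. We expect the
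lower values to be correct over $\mathbb C$, but we have not been able
to prove this.
\end{remark}

Let $F_{2d}$ be the coarse moduli space of complex primitively
polarized K3 surfaces of degree $2d$ with at worst ADE singularities.
As in \cite[Corollary~1.3]{Li}, Theorem~\ref{thm:main} has the
following consequence.

\begin{corollary}
For every $d\ge1$ and $r\ge60$, the quotient by
$\operatorname{SL}_{dr^2+2}$ of the closure of the locus of Chow
points of these surfaces, embedded by $|L^{\otimes r}|$, is a
projective compactification of $F_{2d}$.
\end{corollary}

\subsection{Strategy of the Proof}
As in \cite{Morrison,Li}, we start from Mumford's criterion and
Clifford's inequality, and we treat pencils separately. Li counts the
subspaces in a flag for which Clifford's inequality is nearly sharp.
We need no such count.

Instead, we apply a Koszul complex on the degeneration defined by the
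flag. This bounds the Chow weight in terms of the weight on quadrics,
with a gain measured by a log canonical threshold. Castelnuovo's
argument controls the quadrics once the subspaces of the flag define
birational maps. The earlier subspaces are handled by Okounkov bodies
\cite{LM,BC} and the Brunn--Minkowski inequality, with an error
independent of the degree. Finally, we bound the threshold using the
weights of ADE root systems. The use of such thresholds in stability
criteria goes back to Tian \cite{Tian}, and to Odaka and Sano
\cite{OS} in the algebraic setting.

\subsection{Organization of the paper}
Section~\ref{sec:criterion} expresses Mumford's criterion through a
volume function and proves Proposition~\ref{prop:unstable}.
Section~\ref{sec:koszul} proves the Koszul inequality.
Section~\ref{sec:subsystems} estimates the contributions of the
subspaces of a flag. Section~\ref{sec:proof} bounds the threshold and
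proves the two theorems.

\section{Weighted Flags and Volumes}\label{sec:criterion}

In this section, we reduce Chow stability to a comparison between the
volume and the dimension of the pieces of a filtration.

\subsection{Mumford's Criterion}
We may enlarge the ground field $\Bbbk$, so we assume that it is
uncountable. Let $X$ be a K3 surface with at worst ADE singularities,
and let $A$ be a very ample divisor. We also write $A$ for its
pullbacks. Put
\[
 A^2=2a,\qquad R_q=H^0(X,qA),\qquad V=R_1,\qquad N=\dim V=a+2.
\]
We have $H^1(X,qA)=0$ for all $q\in\mathbb Z$
\cite[Chapter~2, Proposition~3.1]{Huybrechts}.

If $L$ is ample, then $rL$ is very ample for $r\ge3$ in characteristic
different from $2$ \cite{SD}. In every characteristic, it is very
ample for $r\ge7$. Indeed, $2L$ is base-point-free by Reider's
theorem, which holds on $\tX$ by \cite{SB}, and $(r-2)L$ is
$0$-regular with respect to $2L$; see \cite[Example~1.8.22]{PAG}.

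\begin{definition}
A \emph{weighted flag} $\cF$ is a basis $z_1,\dots,z_N$ of $V$ with
integer weights $0=u_1\le\dots\le u_N=T$, where $T>0$. Put
\[
 V_k=\langle z_1,\dots,z_k\rangle,\qquad W=\sum_iu_i,\qquad
 \bar u=W/N,\qquad n(u)=\#\{i:u_i\le u\}.
\]
Let $\cI_k$ be the base ideal of $V_k$. On a smooth model $Y\to\tX$
resolving all the $\cI_k$, write $\cI_k\cO_Y=\cO_Y(-Z_k)$. The
\emph{moving part} of $V_k$ is $B_k=A-Z_k$.
\end{definition}

Let $t$ be the coordinate on $\mathbb A^1\subset\PP^1$. Extend the
ideal $\fJ=\sum_kt^{u_k}\cI_k$ trivially to $X\times\PP^1$, and let
$\pi:\cX\to\PP^1$ be its normalized blowup. The line bundle
\[
 \cL=\fJ\cO_{\cX}\otimes\bigl(\cO_X(A)\boxtimes\cO(T\cdot\infty)\bigr)
\]
is $\pi$-ample and is generated by the sections $t^jz_i$ with
$u_i\le j\le T$. Mumford's degree of contact is
$e(\cF)=6aT-(\cL^3)$. It depends only on the integral closure
of~$\fJ$.

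\begin{theorem}[Mumford {\cite[Theorem~2.9]{Mumford}}]
The embedding defined by $|A|$ is Chow stable if and only if every
weighted flag satisfies
\begin{equation}\label{eq:mumford}
 e(\cF)<6a\bar u.
\end{equation}
It is Chow semistable if and only if the weak inequality always holds.
\end{theorem}

\subsection{Saturated Flags}
We use the standard description of $\cX$ by valuations
(cf.~\cite{BHJ}). For each component $G$ of the central fiber $\cX_0$,
put $v_G=\ord_G/\ord_G(t)$. For $0\ne y\in R_q$, define
\[
 \wt(y)=\max_G\bigl(q\,v_G(\fJ)-v_G(y)\bigr)\in[0,qT].
\]
Thus $\wt(y)\le j/l$ if and only if $t^jy^l$ is locally integral over
$\fJ^{ql}$. The sections of weight at most $j$, together with $0$,
form a subspace $R_q^{\le j}$, and
\begin{equation}\label{eq:sections}
 H^0\bigl(\pi^{-1}(\mathbb A^1),\cL^{\otimes q}\bigr)
 =\bigoplus_{j\ge0}t^jR_q^{\le j}.
\end{equation}
We have $\wt(yy')\le\wt(y)+\wt(y')$ and $\wt(y^l)=l\wt(y)$. Let
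$m_k\ge0$ and $\sum m_k=q$. Since $v_G(\fJ)\le u_k+v_G(\cI_k)$,
\begin{equation}\label{eq:weight-bound}
 \dv_Y(y)\ge\sum_km_kZ_k
 \quad\Longrightarrow\quad \wt(y)\le\sum_km_ku_k.
\end{equation}
In particular, $V_{n(u)}\subseteq V^{\le u}$. We call $\cF$
\emph{saturated} if equality holds for all $u\ge0$.

\begin{lemma}\label{lem:saturation}
Multiplying the weights by a positive integer $m$ multiplies $\wt$,
$W$ and $e(\cF)$ by $m$. For $m$ sufficiently divisible, the resulting
central fiber is reduced. Moreover, it suffices to check
\eqref{eq:mumford} for saturated flags.
\end{lemma}

\begin{proof}
Scaling is the finite flat base change $t\mapsto t^m$. It does not
affect integral dependence, and it multiplies $(\cL^3)$ by $m$.
For $m$ sufficiently divisible, $\wt$ becomes integer-valued. Since
$\wt(y^l)=l\wt(y)$, the bigraded ring
$\bigoplus_{q,j}R_q^{\le j}/R_q^{\le j-1}$ is then reduced. By
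\eqref{eq:sections}, its $\operatorname{Proj}$ is $\cX_0$.

Now choose a basis adapted to the filtration $V^{\le u}$, with weights
given by $\wt$. The new ideal contains $\fJ$ and is integral over it.
Hence $\wt$ and $e(\cF)$ are unchanged, while $W$ does not increase.
If all the new weights vanish, then $e(\cF)=0$ and \eqref{eq:mumford}
holds for $\cF$. Otherwise we obtain a saturated flag, for which
\eqref{eq:mumford} is at least as strong.
\end{proof}

\subsection{The Volume Function}
For $0<u\le T$, the space $R_q^{\le qu}$ contains $z_1^{q-m}R_m$
whenever $m\le qu/T$. These spaces therefore form a graded linear
series containing an ample series. By \cite[\S2.3]{LM}, the limit
\[
 f(u)=\lim_{q\to\infty}q^{-2}\dim R_q^{\le qu}
\]
exists and equals the area of any Okounkov body of this series.
Applying \eqref{eq:weight-bound} with $m_1+m_k=q$ gives
\begin{equation}\label{eq:cone}
 f(u)\ge\tfrac12B_k^2\,\min\{1,u/u_k\}^2,
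\end{equation}
where the minimum is $1$ if $u_k=0$.

Since $h^0(\cX,\cL^{\otimes q})=\sum_{j=0}^{qT}\dim R_q^{\le j}$,
asymptotic Riemann--Roch and dominated convergence give
\begin{equation}\label{eq:volume}
 (\cL^3)=6\int_0^Tf\,du,\qquad e(\cF)=6\int_0^T(a-f)\,du.
\end{equation}
We also have $W=\int_0^T(N-n)\,du$ and $a\bar u=W-2\bar u$.
Consequently, \eqref{eq:mumford} is equivalent to
\begin{equation}\label{eq:target}
 2T+\int_0^T(f-n)\,du>2\bar u.
\end{equation}

\subsection{Unstable Embeddings}
The examples come from deformation to the normal cone of a curve, in
the manner of Ross and Thomas \cite{RT}.

\begin{proof}[Proof of Proposition~\ref{prop:unstable}]
Let $\tX$ be a complex elliptic K3 surface whose Picard group is
generated by a fiber $F$ and a section $O$. The divisor $L=O+(d+1)F$
has square $2d$ and is ample for $d=2$. For $d=1$, it is the pullback
of an ample divisor on the surface obtained by contracting $O$ to a
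node.

Put $m=r(d+1)$ and $A=rO+mF$. Take a basis adapted to the filtration
by $H^0(jO+mF)$, for $0\le j\le r$, and give $z$ the weight
$r-\ord_O(z)$. We have $h^0(mF)=m+1$ and $h^0(jO+mF)=jm-j^2+2$ for
$1\le j\le r$. Hence
\[
 W=\sum_{j=2}^rj(m-2j+1).
\]
The valuation $v(\sum t^jy_j)=\min_j(j+\ord_Oy_j)$ has $v(\fJ)=r$.
Thus $\wt(y)\ge qr-\ord_O(y)$ for $y\in R_q$. Since $uO+mF$ is nef
for $0\le u\le r$, we obtain $f(u)\le mu-u^2$. By \eqref{eq:volume},
$e(\cF)\ge3mr^2-4r^3$. The resulting values are
\[
 \begin{array}{c|ccc}
 (d,r)&(1,3)&(1,4)&(2,3)\\ \hline
 (3mr^2-4r^3)/6a&1&4/3&5/4\\
 \bar u&9/11&23/18&6/5
 \end{array}
\]
In each case $e(\cF)>6a\bar u$.
\end{proof}

\section{A Koszul Inequality}\label{sec:koszul}

For a smooth family of polarized K3 surfaces over a curve, with Hodge
bundle $\lambda$, Grothendieck--Riemann--Roch gives
\[
 (\cL^3)=\deg\pi_*\cL^{\otimes2}-2\deg\pi_*\cL+(a-1)\deg\lambda
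\]
(cf.~\cite{FR}). We prove an inequality of the same form for $\cX$,
with a log canonical threshold in place of the Hodge term. We call a
subspace of $V$ \emph{birational} if it maps $X$ birationally onto its
image.

\begin{proposition}\label{prop:koszul}
Let $\cF$ be a saturated flag such that $V_{n(0)}$ is birational and
$\cX_0$ is reduced. Let $0<c\le1$ be such that $(X,c\dv z_1)$ is log
canonical and all the $cu_i$ are integers. Then
\[
 (\cL^3)\ge\deg\pi_*\cL^{\otimes2}-2\deg\pi_*\cL+cW.
\]
\end{proposition}

The proof uses two lemmas. Both assume the hypotheses of the
proposition.

\begin{lemma}\label{lem:torsion}
We have $R^1\pi_*\cO_{\cX}=0$. For general $\sigma\in H^0(\cL)$, the
kernel of $\sigma:R^2\pi_*\cL^{-1}\to R^2\pi_*\cO_{\cX}$ is
torsion-free.
\end{lemma}

\begin{proof}
Away from $t=0$ the family is a product, and both assertions are
clear. For a flat proper family over a smooth curve, $R^1\pi_*\cO$ has
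no torsion at a point whose fiber satisfies $h^0(\cO)=1$. This proves
the first assertion, since $\cX_0$ is reduced and connected.

The divisor $S=\{\sigma=0\}$ is flat over $\PP^1$, and the kernel in
question is $R^1\pi_*\cO_S$. It remains to show that
$h^0(\cO_{S_0})=1$. By semicontinuity, we may take $S$ to be the
generic member, defined over the function field $K$ of $|\cL|$.

Since $H^1(X,-A)=0$, we have $\pi_*\cO_S=\cO$, so $S_0$ is connected.
It is reduced, because the universal divisor over $\cX_0$ is a
projective bundle. Hence $H^0(\cO_{S_0})$ is a finite field extension
of $K$, and it embeds in the function field of each component of
$S_0$. The component on the strict transform of $X\times\{0\}$ is
birational to the generic hyperplane section of the image of $X$ under
$V_{n(0)}$. It is therefore geometrically integral, and
$H^0(\cO_{S_0})=K$.
\end{proof}

Put $\cE=\pi_*\cL$. Since $\cF$ is saturated, $\cE$ has basis
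$t^{u_i}z_i$ over $\mathbb A^1$. Let $\cE'\supseteq\cE$ be the bundle
that agrees with $\cE$ away from $0$ and has basis $t^{(1-c)u_i}z_i$
over $\mathbb A^1$. Then
\begin{equation}\label{eq:degrees}
 \deg\cE=\sum_i(T-u_i),\qquad \deg\cE'=\deg\cE+cW.
\end{equation}

\begin{lemma}\label{lem:adjoint}
Multiplication by a generator $\omega$ of $H^0(X,\omega_X)$ maps
$\cE'$ into $\pi_*(\omega_{\cX/\PP^1}\otimes\cL)$.
\end{lemma}

\begin{proof}
The canonical sheaf is reflexive, so it suffices to check regularity
along each component $G$ of $\cX_0$. The pair
$(X\times\mathbb A^1,\ c\dv z_1+\dv t)$ is log canonical, as one sees
on the product of a log resolution with $\mathbb A^1$. Since
$\ord_G(t)=1$ and $u_1=0$, this gives
\[
 \ord_G(\omega\wedge dt)\ge c\ord_G(z_1)\ge c\ord_G(\fJ).
\]
On the other hand,
\[
 \ord_G\bigl(t^{(1-c)u_i}z_i\bigr)\ge(1-c)\ord_G(t^{u_i}z_i)
 \ge(1-c)\ord_G(\fJ).
\]
The sum of the two orders is at least $\ord_G(\fJ)$, as required.
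\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:koszul}]
Choose general sections $\sigma_1,\sigma_2,\sigma_3$ of $\cL$. Their
common zero scheme $\Gamma$ is finite and disjoint from $\cX_0$. It
thus lies in the Cohen--Macaulay locus and has length $(\cL^3)$. The
Koszul complex splits into exact sequences
\[
 0\to\cL^{-1}\to\cO_{\cX}^{\oplus3}\to\cM\to0,\qquad
 0\to\cM\to\cL^{\oplus3}\to\cI_\Gamma\cL^{\otimes2}\to0.
\]
The first shows that $\pi_*\cM$ has rank $3$ and contains
$\cO^{\oplus3}$, so $\deg\pi_*\cM\ge0$. Let $\cQ$ be the cokernel of
$\cE^{\oplus3}\to\pi_*(\cI_\Gamma\cL^{\otimes2})$. The second sequence
gives
\begin{equation}\label{eq:koszul-degree}
 \deg\pi_*\cL^{\otimes2}-(\cL^3)
 \le\deg\pi_*(\cI_\Gamma\cL^{\otimes2})\le3\deg\cE+\deg\cQ.
\end{equation}
By Lemma~\ref{lem:torsion},
\[
 \cQ\subseteq R^1\pi_*\cM
 =\ker\bigl(R^2\pi_*\cL^{-1}\to(R^2\pi_*\cO_{\cX})^{\oplus3}\bigr),
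\]
and $\cQ$ is locally free. The inclusion is generically an equality,
because $H^1(X,A)=0$. By Serre duality, the generic fiber of $\cQ$ is
the annihilator of $\sigma_1,\sigma_2,\sigma_3$ in
$V^\vee\otimes\Bbbk(t)$.

The $\sigma_j$ span a subbundle $\cO^{\oplus3}\subset\cE'$. Away from
$0$, this holds because $\cE$ is globally generated of rank at least
$4$. At $0$, it holds because $u_1=u_2=u_3=0$ and the coefficients of
$z_1,z_2,z_3$ in the $\sigma_j$ are general.

Lemma~\ref{lem:adjoint} and the trace map
$R^2\pi_*\omega_{\cX/\PP^1}\to\cO_{\PP^1}$ now give a generically
perfect pairing of vector bundles
\[
 (\cE'/\cO^{\oplus3})\otimes\cQ\longrightarrow\cO_{\PP^1}.
\]
Hence $\deg\cQ\le-\deg\cE'=-\deg\cE-cW$. Substituting in
\eqref{eq:koszul-degree} completes the proof.
\end{proof}

\section{Estimates for Linear Subsystems}\label{sec:subsystems}

We estimate the integral in \eqref{eq:target} on three intervals.
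Throughout this section, $\cF$ is saturated. The integral estimates
are homogeneous in the weights, so we may scale the weights freely.

\subsection{Birational Subspaces}
The next lemma records the classical inequalities of Clifford and
Castelnuovo in a form valid in every characteristic. Over $\mathbb C$,
the first is also \cite[Proposition~3.2]{Li}. Let $V_k^2\subseteq R_2$
be the span of the products of two elements of $V_k$.

\begin{lemma}\label{lem:classical}
If $B_k^2>0$, then $B_k^2\ge2k-4$. If $V_k$ is birational, then
$\dim V_k^2\ge4k-6$.
\end{lemma}

\begin{proof}
The image $\Sigma\subset\PP^{k-1}$ has degree at least $k-2$. This
proves the first assertion unless $V_k$ is birational. In that case, a
general member $C$ of the moving system on $Y$ is integral. Since
$K_Y$ is effective, $\cO_C(B_k)$ is special. Clifford's inequality,
which holds on integral Gorenstein curves, gives $k-1\le B_k^2/2+1$.

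For the second assertion, let $C'$ be a general hyperplane section of
$\Sigma$. It is integral and spans $\PP^{k-2}$. Its generic hyperplane
section is $\operatorname{Spec}E$, where $E/K$ is a separable field
extension of degree $B_k^2$. This extension has no proper intermediate
field. Indeed, the variety of hyperplanes with two distinct marked
points of $C'$ is irreducible, so the monodromy is doubly transitive.

The linear forms, divided by a fixed one, span a $K$-subspace
$U\subseteq E$ of dimension $k-2$. The linear Kneser theorem
\cite{HLX} states that either $\dim U^2\ge2\dim U-1$, or $U^2$ is
stable under a subfield strictly containing $K$. In the latter case
$U^2=E$. In both cases $\dim U^2\ge2k-5$. Restricting successively to
the two hyperplanes gives
\[
 \dim V_k^2\ge k+(k-1)+(2k-5)=4k-6.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:birational}
Let $\tau\in[0,T]$ be rational, and suppose that $V_{n(\tau)}$ is
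birational. Let $c\in(0,1]$ be rational with $(X,c\dv z_1)$ log
canonical. Then
\[
 \int_\tau^T(f-n)\,du\ge
 -(T-\tau)-\frac{T-u_{N-2}}2+\frac{cN}6(\bar u-\tau).
\]
\end{proposition}

\begin{proof}
Suppose first that $\tau=0$. After scaling,
Proposition~\ref{prop:koszul} applies. Choose inductively a set of
monomials $z_iz_j$ such that, for every $k$, those with $i,j\le k$
form a basis of $V_k^2$. Put $h_k=\dim V_k^2$ and
$\Delta_k=u_{k+1}-u_k$. Let $\gamma_k$ be the total number of factors
$z_i$ with $i\le k$ in the chosen monomials. Since
$\wt(z_iz_j)\le u_i+u_j$,
\[
 \deg\pi_*\cL^{\otimes2}\ge\sum_{z_iz_j\ \mathrm{chosen}}(2T-u_i-u_j)
 =\sum_{k=1}^{N-1}\gamma_k\Delta_k.
\]

Exactly $h_k$ chosen monomials have both factors in $V_k$. For
$k+l\le N$, at least $h_{k+l}-\binom{l+1}2$ have some factor in $V_k$.
Thus
\[
 \gamma_k\ge h_k+h_{k+l}-\binom{l+1}2.
\]
If $\Delta_k>0$, then $V_k$ is birational. Taking $l=\min\{3,N-k\}$
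and using Lemma~\ref{lem:classical}, we get $\gamma_k\ge8k-6$ for
$k\le N-3$, and $\gamma_k\ge8k-9$ for $k=N-2,N-1$. Moreover,
$\deg\cE=\sum k\Delta_k=\int_0^Tn\,du$.
Proposition~\ref{prop:koszul} therefore gives
\[
 (\cL^3)\ge6\int_0^Tn\,du-6T-3(T-u_{N-2})+cW.
\]
By \eqref{eq:volume}, this is the assertion for $\tau=0$.

For $\tau=T$, the right-hand side of the assertion is nonpositive.
For $0<\tau<T$, scale so that $\tau$ is an integer, and let $\cF'$ be
the flag with the same basis and weights $u_i'=\max\{u_i-\tau,0\}$.
Since $t^\tau\fJ'\subseteq\fJ$, we have $\wt\le\wt'+q\tau$ on $R_q$.
Hence $\cF'$ is saturated, and its volume function at $u$ is at most
$f(u+\tau)$. Its counting function is $n(u+\tau)$. We also have
$W'\ge W-N\tau$ and $u_N'-u_{N-2}'\le T-u_{N-2}$. The first case,
applied to $\cF'$, proves the assertion.
\end{proof}

\subsection{Slicing along a Pencil}
By a \emph{pencil} we mean a morphism $Y\to\PP^1$ equal to its own
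Stein factorization, where $Y$ may be replaced by a further blowup.
Since $H^1(\cO_Y)=0$, every dominant rational map to a curve gives a
pencil. A general fiber $F$ is integral
\cite[Corollary~7.3]{Badescu}, and $p_a(F)\ge1$ because
$K_Y\cdot F\ge0$.

\begin{lemma}\label{lem:slices}
For each pencil, there are a compact convex set
$\Omega\subset\mathbb R\times[0,T]$ projecting onto $[0,T]$ and a
concave, upper semicontinuous function $\ell\ge0$ on $\Omega$ with the
following properties.
\begin{enumerate}
\item For $u>0$, we have $f(u)=\int\ell(x,u)\,dx$.
\item We have $\ell(0,T)\ge A\cdot F$.
\item If $k=n(u)$, then
\[
 k\le\sum_{j\in\mathbb Z,\ (j,u)\in\Omega}
 \max\bigl\{1,\min\{B_k\cdot F,\lfloor\ell(j,u)\rfloor\}\bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many systems $|B_k-jF|$ with $j\ge0$ are nonempty, and
they depend only on the class of $F$. We may assume that $Y$ resolves
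all of them. Let $B_{k,j}$ be their moving parts. Fix an effective
$\mathbb Q$-divisor $Z$ such that $H=A-Z$ is ample on $Y$. Now choose
a general fiber $F$ and a general point $p\in F$, and let $\nu$ be the
rank two valuation of the flag $(F,p)$.

Following \cite{BC}, let $\widehat\Omega$ be the closure of
\[
 \bigl\{(\nu(y)/q,\,u):q\ge1,\ 0\ne y\in R_q,\
 \wt(y)/q\le u\le T\bigr\}.
\]
This is a compact convex set. Its section at height $u>0$ contains the
Okounkov body of the series $R_q^{\le qu}$, and is contained in the
corresponding body for every larger value of $u$. The area of the
section is continuous in $u$, so it equals $f(u)$. Let $\Omega$ be the
projection of $\widehat\Omega$ forgetting the second coordinate, and
let $\ell$ be the length of the fibers. This gives (1).

For small rational $\epsilon>0$, the divisor
$D=(1-\epsilon)B_{k,j}+\epsilon H$ is ample. For $q$ large and
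divisible, $H^0(Y,qD)\to H^0(F,qD)$ is therefore surjective. The
vanishing orders at $p$ of these restrictions range from $0$ to at
least $qD\cdot F-p_a(F)$. Multiply the sections of $qD$ by the
equations of $q\epsilon Z$, of $q(1-\epsilon)(Z_k+jF)$, and of
$q(1-\epsilon)$ times the fixed part of $|B_k-jF|$. By
\eqref{eq:weight-bound}, we obtain elements of $R_q$ of weight at most
$q(1-\epsilon)u_k+q\epsilon T$. Letting $q\to\infty$ and then
$\epsilon\to0$ gives
\[
 (j,u)\in\Omega,\qquad \ell(j,u)\ge B_{k,j}\cdot F
 \qquad(u_k\le u\le T).
\]
The case $k=N$, $j=0$ is (2).

Filter $V_k$ by the order of vanishing along $F$. The $j$-th graded
piece, if nonzero, embeds in $H^0(F,B_{k,j})$. Since $p_a(F)\ge1$, this
space has dimension at most $\max\{1,B_{k,j}\cdot F\}$. As
$B_{k,j}\cdot F\le B_k\cdot F$, assertion (3) follows.
\end{proof}

For a given pencil, put $m(u)=\max_x\ell(x,u)$. This function is
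concave and continuous on $[0,T]$. Let $x_y(u)$ be the length of the
interval $\{x:\ell(x,u)\ge y\}$, or $0$ if it is empty. Then
$f(u)=\int_0^\infty x_y(u)\,dy$, and $y\mapsto x_y(u)$ is concave on
$[0,m(u)]$.

\begin{lemma}\label{lem:low-degree}
Let $u>0$ and $k=n(u)$. If $B_k\cdot F\le2$ and $m(u)\ge4$, then
$f(u)\ge\frac43(k-2)$.
\end{lemma}

\begin{proof}
An interval of length $x$ contains at most $x+1$ integers, so
Lemma~\ref{lem:slices} gives $k\le x_0+x_2+2$. Concavity on $[0,4]$
gives $x_2\ge x_0/2$ and $f(u)\ge x_0+2x_2$. Hence
$f(u)\ge\frac43(x_0+x_2)$.
\end{proof}

\subsection{The Initial Part of the Flag}
For an integer $s\ge5$, consider the condition
\begin{equation}\tag{$\ast_s$}
 \begin{gathered}
 a\ge s^2,\quad\text{and}\quad A\cdot C\ge s\\
 \text{for every effective divisor $C\ne0$ on $\tX$ with $C^2\ge0$.}
 \end{gathered}
\end{equation}
Assume it for the rest of this section, and put $\tau_0=4T/s$. Every
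pencil then has $m(T)\ge A\cdot F\ge s$. By concavity, $m(u)\ge4$ for
$u\ge\tau_0$.

We will use the pencil defined by $V_2$. For this pencil, $B_k^2=0$
implies $B_k\cdot F=0$. Indeed, for $k\ge2$ the divisor $B_k$ is nef,
$B_k-B_2$ is effective, and $B_2$ is a positive multiple of $F$.

\begin{proposition}\label{prop:initial}
We have
\[
 \int_0^{\tau_0}(f-n)\,du\ge-2\tau_0-\frac T{s-3}.
\]
\end{proposition}

\begin{proof}
Use the pencil defined by $V_2$, and let $\tau_*\le\tau_0$ be the
least $u$ with $m(u)\ge4$. For $u>\tau_*$, we have $f(u)\ge n(u)-2$.
If $B_{n(u)}^2>0$, this follows from \eqref{eq:cone} and
Lemma~\ref{lem:classical}. Otherwise it follows from
Lemma~\ref{lem:low-degree}, the case $n(u)=1$ being trivial.

For $u<\tau_*$, we have $\ell<4$, so Lemma~\ref{lem:slices} gives
\[
 n(u)\le x_0(u)+x_2(u)+x_3(u)+2+\mathbf 1_{\{m(u)\ge3\}}.
\]
Since $m$ is concave and $m(T)\ge s$, the interval on which $3\le m<4$
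has length at most $T/(s-3)$. Put $\Phi(y)=\int_0^{\tau_*}x_y(u)\,du$.
As $\int_0^{\tau_*}f\,du\ge\int_0^4\Phi\,dy$, it remains to prove
\[
 \int_0^4\Phi(y)\,dy\ge\Phi(0)+\Phi(2)+\Phi(3).
\]

The number $\Phi(y)$ is the area of the section at height $y$ of the
convex set
\[
 \{(x,y,u):(x,u)\in\Omega,\ u\le\tau_*,\ 0\le y\le\ell(x,u)\}.
\]
These sections are nonempty for $0\le y\le4$. By the Brunn--Minkowski
inequality, $\psi_y=\sqrt{\Phi(y)}$ is concave on $[0,4]$. It is also
nonincreasing. Thus $2\psi_2\ge\psi_0$ and $\psi_2\ge\psi_3$. Linear
interpolation of $\psi$ at $0,2,3,4$ gives
\begin{align*}
 \int_0^4\Phi\,dy
 &\ge\tfrac23(\psi_0^2+\psi_0\psi_2+\psi_2^2)
   +\tfrac13(\psi_2^2+\psi_2\psi_3+\psi_3^2)+\tfrac13\psi_3^2\\
 &=\psi_0^2+\psi_2^2+\psi_3^2
   +\tfrac13\psi_0(2\psi_2-\psi_0)+\tfrac13\psi_3(\psi_2-\psi_3).
\end{align*}
The last two terms are nonnegative.
\end{proof}

\subsection{The Remaining Subspaces}

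\begin{proposition}\label{prop:middle}
If $u\ge\tau_0$ and $V_{n(u)}$ is not birational, then $f(u)\ge n(u)$.
\end{proposition}

\begin{proof}
Put $k=n(u)$. By \eqref{eq:cone}, we have $f(u)\ge a(u/T)^2\ge16$ and
$f(u)\ge B_k^2/2$. We may therefore assume that $k\ge17$ and
$B_k^2<2k$. By Lemma~\ref{lem:low-degree}, it suffices to find a
pencil with $B_k\cdot F\le2$. If $B_k^2=0$, take the pencil defined
by~$V_2$.

If $B_k^2>0$, then $V_k$ defines a map of degree $2$ onto a surface
$\Sigma\subset\PP^{k-1}$ of degree $\delta\in\{k-2,k-1\}$. Let $S$ be
the minimal resolution of the normalization of $\Sigma$, and let $H$
be the pullback of a general hyperplane section. The curve $H$ is
integral, and $h^0(\cO_H(H))\ge k-1\ge\delta\ge15$. By Clifford's
inequality, $\cO_H(H)$ is nonspecial, so $p_a(H)\le1$. Then
$K_S\cdot H<0$, and $S$ is birationally ruled. Since $Y$ dominates no
curve of positive genus, $S$ is rational.

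Suppose that $p_a(H)=1$. By Riemann--Roch, $K_S+H$ is effective. It is
orthogonal to $H$, so it is supported on exceptional curves. By
minimality, it has nonnegative degree on each of these curves, so it
is zero. This gives $\delta=K_S^2\le9$, a contradiction.

Thus $p_a(H)=0$, and Riemann--Roch gives $h^0(S,H)\ge\delta+2$. The
system $|H|$ maps $S$ birationally onto a surface of minimal degree
$\delta>4$, which is a rational normal scroll, possibly a cone
\cite{EH}. Its ruling gives a pencil with $B_k\cdot F\le2$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first bound the log canonical threshold of a member of $|A|$, and
then add the estimates of Section~\ref{sec:subsystems}. Since
$\tX\to X$ is crepant, thresholds can be computed on $\tX$.

\subsection{Multiplicities on the Minimal Resolution}
We normalize the roots of an ADE root system to have square $2$.

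\begin{lemma}\label{lem:gap}
Let $\lambda_1,\dots,\lambda_b$ be nonzero dominant weights of
irreducible ADE root systems of rank at most $21$, where $b\ge0$.
Then $\rho=\sum\lambda_i^2-2$ satisfies $\rho\le-1/30$, $\rho=0$, or
$\rho\ge1/42$.
\end{lemma}

\begin{proof}
The minuscule weights have square $j(p-j)/p$ for $A_{p-1}$, square $1$
or $l/4$ for $D_l$, square $4/3$ for $E_6$, and square $3/2$ for
$E_7$. Every other nonzero dominant weight has square at least $2$.
Thus each $\lambda_i^2$ is either $1-1/p$ with $2\le p\le22$, or
$1+\epsilon$ with
\[
 \epsilon\in\{0,\tfrac15,\tfrac14,\tfrac13,\tfrac37,\tfrac12\}
 \quad\text{or}\quad\epsilon\ge\tfrac59.
\]

If $b\le1$, then $\rho$ has denominator at most $22$. If $b=2$, then
$\rho$ has the form $-1/p-1/p'$, $\epsilon-1/p$ or
$\epsilon+\epsilon'$. Each of these is zero or has absolute value at
least $1/30$. If $b=3$ and all the squares are less than $1$, then
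$\rho=1-1/p-1/p'-1/p''$. Its nonzero values closest to zero are
$-1/30$ and $1/42$, attained at $(2,3,5)$ and $(2,3,7)$. In all
remaining cases, $\rho=0$ or $\rho\ge1/6$.
\end{proof}

\begin{lemma}\label{lem:multiplicity}
Assume $(\ast_s)$. Every coefficient of a divisor $D\in|A|$ on $\tX$
is at most $12a/s$.
\end{lemma}

\begin{proof}
Let $E$ be a component of $D$. If $E^2\ge0$, its coefficient is at
most $A^2/(A\cdot E)\le2a/s$. Suppose that $E^2=-2$. Its coefficient
is at most $\xi=\sup\{x:A-xE\text{ is big}\}$.

For $0<x<\xi$, let $A-xE=P_x+N_x$ be the Zariski decomposition, and
put $\varphi(x)=P_x\cdot E$. If $\varphi(x)=0$, then
$A\cdot P_x=P_x^2\le A^2$, and the Hodge index theorem gives
$P_x\equiv A$, which is impossible. Hence $\varphi>0$, and $E$ is not
a component of $N_x$. The coefficients of $N_x$ are convex in $x$ and
vanish at $0$. It follows that the support of $N_x$ increases with $x$
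and that $\varphi$ is concave and piecewise linear. Since
$\frac d{dx}P_x^2=-2\varphi(x)$, we have $\int_0^\xi\varphi\,dx=a$.

Consider an interval on which the support of $N_x$ is constant. This
support is an ADE configuration of rank at most $21$. Let $E^*$ be the
projection of $E$ to its orthogonal complement. The slope of $\varphi$
is $-(E^*)^2$. Intersection with $E$ defines a nonzero dominant weight
$\lambda_i$ on each connected component meeting $E$, and
\[
 (E^*)^2=\sum\lambda_i^2-2.
\]
By Lemma~\ref{lem:gap}, the slope is at least $1/30$, zero, or at most
$-1/42$.

If the slope is zero, then $E^*$ is effective, has connected support,
and is orthogonal to all its components. Its intersection matrix is
thus that of an extended Dynkin diagram. Since $E$ has coefficient $1$
in $E^*$, the divisor $lE^*$ is integral for some $1\le l\le6$. On such
an interval, $(\ast_s)$ gives $\varphi=A\cdot E^*\ge s/6$.

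Concavity now gives
\[
 \varphi(x)\ge\min\Bigl\{\frac x{30},\ \frac s6,\
 \frac{\xi-x}{42}\Bigr\}.
\]
Either $\xi\le12s$, or integration gives $a\ge s(\xi-6s)/6$. Since
$s\le a/s$, both cases imply $\xi\le12a/s$.
\end{proof}

\begin{lemma}\label{lem:lct}
Assume $(\ast_s)$. If the coefficients of $D\in|A|$ on $\tX$ are at
most $M$, then
\[
 \lct(D)^{-1}\le M+2a/s.
\]
\end{lemma}

\begin{proof}
Fix $p\in\tX$. Let $\Theta_j$ be the reduced sum of the components
through $p$ having coefficient at least $j$. At most $M$ of these
divisors are nonzero. Their sum is at most $D$ and equals $D$ near
$p$. Since $\lct_p^{-1}$ is subadditive, it suffices to prove
\begin{equation}\label{eq:reduced-lct}
 \lct_p(\Theta)^{-1}\le1+\frac{A\cdot\Theta}s
\end{equation}
for a reduced curve $\Theta$ all of whose components contain $p$.

Let $\mu$, $\delta$ and $b\le\mu$ be the multiplicity, the
$\delta$-invariant and the number of branches of $\Theta$ at $p$.
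Then $\delta\ge\binom\mu2$ and
\[
 \Theta^2=2p_a(\Theta)-2\ge2\delta-2b.
\]
If $\Theta^2\ge0$, then $(\ast_s)$ and the Hodge index theorem give
$A\cdot\Theta/s\ge\max\{1,\sqrt{2\Theta^2}\}$.

If $p$ is an ordinary $\mu$-fold point, then
$\lct_p(\Theta)^{-1}=\max\{1,\mu/2\}$ and $\Theta^2\ge\mu(\mu-3)$.
This implies \eqref{eq:reduced-lct}. Otherwise $\mu\ge2$, and either
$b<\mu$ or $\delta>\binom\mu2$. Hence $\Theta^2\ge(\mu-1)(\mu-2)$, and
so $A\cdot\Theta/s\ge\mu-1$. Now \eqref{eq:reduced-lct} follows from
$\lct_p(\Theta)^{-1}\le\mu$.
\end{proof}

\subsection{Summation of the Estimates}

\begin{proposition}\label{prop:criterion}
Assume $(\ast_s)$, and let $\theta\in(0,1]$ be rational. Suppose that
$\lct(D)\ge6\theta/N$ for all $D\in|A|$, and that
\begin{equation}\label{eq:numerical}
 \frac{4(1+\theta)}s+\frac1{s-3}
 +(2-\theta)\Bigl(\frac23+\frac2{s^2}\Bigr)<1.
\end{equation}
Then the embedding defined by $|A|$ is Chow stable.
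\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{lem:saturation}, some saturated flag
satisfies $e(\cF)\ge6a\bar u$. Put $\beta=T-u_{N-2}$.

We first bound $\bar u$. If $B_{N-2}^2=0$, then $B_{N-2}\sim lF$ for a
pencil, with $l\ge N-3$. This gives $2a\ge(a-1)s$, which is
impossible. Hence $B_{N-2}^2\ge2(a-2)$ by Lemma~\ref{lem:classical}.
Using \eqref{eq:volume} and \eqref{eq:cone} with $k=N-2$, we obtain
\begin{equation}\label{eq:mean}
 \bar u\le\int_0^T\Bigl(1-\frac fa\Bigr)du
 \le\frac23u_{N-2}+\frac{2T}a
 \le\Bigl(\frac23+\frac2{s^2}\Bigr)T-\frac23\beta.
\end{equation}

Let $\tau$ be the least $u\in[\tau_0,T]$ for which $V_{n(u)}$ is
birational. Apply Proposition~\ref{prop:initial} on $[0,\tau_0]$,
Proposition~\ref{prop:middle} on $[\tau_0,\tau)$, and
Proposition~\ref{prop:birational} with $c=6\theta/N$ on $[\tau,T]$.
Since $(1-\theta)\tau\ge(1-\theta)\tau_0$, adding the estimates gives
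\[
 2T+\int_0^T(f-n)\,du-2\bar u
 \ge T-(1+\theta)\tau_0-\frac T{s-3}-\frac\beta2-(2-\theta)\bar u.
\]
Substitute \eqref{eq:mean}. The coefficient of $\beta$ becomes
$\frac23(2-\theta)-\frac12>0$, and the coefficient of $T$ is positive
by \eqref{eq:numerical}. Thus \eqref{eq:target} holds, contrary to the
choice of $\cF$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}
Suppose first that $(\ast_{60})$ holds. Lemmas~\ref{lem:multiplicity}
and~\ref{lem:lct} give $\lct(D)^{-1}\le14a/60<7N/30$ for all
$D\in|A|$. We may therefore take $s=60$ and $\theta=5/7$ in
Proposition~\ref{prop:criterion}. The left-hand side of
\eqref{eq:numerical} is
\[
 \frac4{35}+\frac1{57}+\frac67+\frac1{1400}<0.99,
\]
so the embedding is Chow stable.

In the situation of Theorem~\ref{thm:general}, we have
$a=g-1\ge60^2$. A nonzero effective divisor of nonnegative square on
$\tX$ moves by Riemann--Roch. Some member of its linear system
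therefore contains an integral curve $C$ with $C^2\ge0$. If $C^2=0$,
then $A\cdot C\ge60$ by hypothesis. If $C^2\ge2$, then
$A\cdot C\ge2\sqrt a$ by the Hodge index theorem. Hence $(\ast_{60})$
holds, and Theorem~\ref{thm:general} follows.

Now let $A=rL$. Then $a\ge r^2$. For $C\ne0$ effective with $C^2\ge0$,
the number $A\cdot C$ is a positive multiple of $r$. Thus $(\ast_s)$
holds whenever $r\ge s$, which proves Theorem~\ref{thm:main} for
$r\ge60$.

Finally, suppose that $X$ is smooth and $r\ge30$. Every coefficient of
$D\in|A|$ is at most $L\cdot A=2a/r$. Lemma~\ref{lem:lct} gives
$\lct(D)^{-1}\le4a/30<N/6$, so we may take $s=30$ and $\theta=1$. The
left-hand side of \eqref{eq:numerical} is
\[
 \frac4{15}+\frac1{27}+\frac23+\frac1{450}<0.98.
\]
Proposition~\ref{prop:criterion} completes the proof.\qed

\end{document}
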